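\documentclass[11pt,letterpaper,abstract=true]{scrartcl}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[UKenglish]{babel}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\Cmax}{C_{\max}}
\newcommand{\eps}{\varepsilon}
\newcommand{\len}{\operatorname{len}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Up}{\operatorname{Up}}
\newcommand{\Down}{\operatorname{Down}}
\setkomafont{disposition}{\normalfont\bfseries}
\setkomafont{title}{\normalfont\LARGE\bfseries}
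\title{Down to Two: A $(2+\eps)$-Approximation for Moldable Precedence Scheduling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider nonpreemptive scheduling of moldable jobs on $m$ identical processors, with arbitrary precedence constraints and the makespan objective.
Jobs are monotone: additional processors never increase a job's duration and never decrease its work.
Jansen and Ohnesorge recently obtained a $2.8027$-approximation under the further assumption that work is convex in duration.
Without convexity, no factor below $2+\sqrt2$ has been reported.
For every fixed $\eps>0$, we give a deterministic polynomial-time $(2+\eps)$-approximation that needs no convexity and allows $m$ to be part of the input.
By a result of Svensson, every constant factor below two is NP-hard to achieve under a variant of the Unique Games Conjecture.
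For each fixed $m$, our guarantee improves to $2-1/m+\eps$.
\end{abstract}

{\small\noindent\textbf{Keywords.} Moldable scheduling, precedence constraints, approximation algorithms, network flows, dynamic programming.\par}

\section{Introduction}\label{sec:intro}

When every job uses one processor, Graham's list rule~\cite{Gra66} schedules any precedence graph within twice the optimum.
Jobs that may use several processors create two further obstacles.
Their allocations must keep both the paths short and the total work small.
In addition, a ready job may have to wait although many processors are idle, because it needs even more of them.
Previous algorithms lose a constant factor at each obstacle.
We show that both losses can be made arbitrarily small in the following model.

\begin{definition}[Moldable Scheduling with Precedence Constraints]
We are given $m$ identical processors, a directed acyclic graph $G=(J,E)$ on $n\ge1$ jobs, and for each job $j$ a table of positive rationals $t_j(1),\ldots,t_j(m)$.
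A schedule gives each job an allocation $p_j\in\{1,\ldots,m\}$ and a start time $S_j\ge0$, and runs it on $p_j$ processors during $[S_j,S_j+t_j(p_j))$.
It may never use more than $m$ processors, and for $(i,j)\in E$ it must complete $i$ by the time it starts $j$.
We seek a schedule whose last completion time $\Cmax$ is smallest, and write $\OPT$ for this minimum.
\end{definition}

The tables are listed in full in the input, and a job may use any set of processors of the chosen size.
We call the jobs \emph{monotone} if
\begin{equation}\label{eq:monotone}
t_j(p+1)\le t_j(p)\quad\text{and}\quad p\,t_j(p)\le(p+1)\,t_j(p+1)
\qquad(j\in J,\ 1\le p<m).
\end{equation}
The product $p\,t_j(p)$ is the \emph{work} of $j$ on $p$ processors.
This is the model of Jansen and Ohnesorge~\cite{JO26} with their convexity assumption removed.

\paragraph{Our Result.}
We lower the factor $2.8027$ of~\cite{JO26} to $2+\eps$ and extend the guarantee to all monotone jobs.

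\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, there is a deterministic polynomial-time $(2+\eps)$-approximation for monotone moldable jobs with arbitrary precedence constraints, where the number of processors is part of the input.
\end{theorem}

The constant two is conditionally optimal.
The tables $t_j(p)=1$ are monotone and convex, and they encode the scheduling of sequential unit jobs, for which one may assume $m\le n$.
Svensson~\cite{Sve11} proved that this problem is NP-hard to approximate within any constant below two, assuming the variant of the Unique Games Conjecture due to Bansal and Khot~\cite{BK09}.

Theorem~\ref{thm:main} combines two procedures, each with a sharper guarantee in its own range.

\begin{theorem}\label{thm:ranges}
The same problem admits the following deterministic algorithms.
\begin{enumerate}[label=\textup{(\alph*)}]
\item One algorithm runs in polynomial time and has ratio $2+O\bigl((\log m/m)^{1/4}\bigr)$ as $m\to\infty$.
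\item Given a rational $\eps\in(0,1]$, the other has ratio $2-1/m+\eps$ and runs in time $(n+1)^{O(m^2/\eps^2)}$ times a polynomial in the input length.
\end{enumerate}
\end{theorem}

The first procedure sends a flow of processors through the precedence graph.
The dual solution gives each job a time window, and a uniformly random slot in that window rarely meets an overload.
The second procedure is a dynamic program that repeatedly cuts a schedule in two.
At each cut it sets aside a batch of jobs that list scheduling handles with almost no idle time, after which both sides have short descriptions.
The exponent in Theorem~\ref{thm:main} comes from this second procedure and is $O(\eps^{-12})$.
For moderate $m$, the algorithm is therefore much slower than that of~\cite{JO26}.

Earlier algorithms for general precedence graphs first choose allocations, then cap them, and finally apply list scheduling.
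The first step is a discrete time--cost tradeoff problem, for which Skutella~\cite{Sku98} gave bicriteria approximations.
For monotone jobs, Lep\`ere, Trystram, and Woeginger~\cite{LTW02} reached the factor $3+\sqrt5$ in this way, and Jansen and Zhang~\cite{JZ06} reduced it to about $4.7306$.
Chen~\cite{Che18} reported an iterative method whose factor tends to $2+\sqrt2$.

Smaller factors have required further assumptions on the tables.
Jansen and Zhang~\cite{JZ12} obtained about $3.2919$ for concave speedup.
For the larger class in which work is convex in duration, Chen and Chu~\cite{CC13} obtained $2+\sqrt2$.
Chen~\cite{Che26} improved these two factors to about $2.9739$ and $3.0162$.
Independently, Jansen and Ohnesorge~\cite{JO26} reached $2.8027$ for the convex class by averaging over many thresholds and caps.
Chen also showed that, within his analysis of rounding, capping, and list scheduling, no rounding rule gives a factor below $(3+\sqrt5)/2\approx2.618$.
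If jobs may be preempted and reallocated, Makarychev and Panigrahi~\cite{MP14} achieve $2+\eps$ for concave speedup.

\paragraph{Related Techniques.}
Treating processors as a flow through the precedence graph goes back to Prasanna and Musicus~\cite{PM96}, who studied divisible processors and power-law speedup.
The duality between flows and project timetables appears in Fulkerson~\cite{Ful61}.
Our network with parallel unit arcs is of the kind used to compute equilibria of congestion games~\cite{FPT04}.
We select slots by randomised rounding and conditional expectations~\cite{RT87,Rag88}, and we remove and reinsert troublesome jobs as Levey and Rothvoss~\cite{LR16} do for unit jobs.

G\"unther, K\"onig, and Megow~\cite{GKM14} gave an approximation scheme for moldable jobs whose precedence order has bounded width.
The recent exact algorithms for sequential unit jobs on three machines~\cite{Ope26} and on any fixed number of machines~\cite{Jan26} use dynamic programs over job sets with descriptions of bounded size.
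We adopt this principle, but obtain the descriptions by removing batches and use none of their structural results.

\paragraph{Organisation.}
Section~\ref{sec:algorithm} describes both procedures in terms of free parameters, and Section~\ref{sec:analysis} bounds their makespans.
Section~\ref{sec:parameters} fixes the parameters.
Section~\ref{sec:final} bounds the running times and proves the two theorems.
The appendix contains a routine discretisation of time.

\section{The Algorithm}\label{sec:algorithm}

Let $[k]=\{1,\ldots,k\}$.
We write $i\prec j$, and call $i$ a \emph{predecessor} of $j$ and $j$ a \emph{successor} of $i$, if $G$ has a directed path of positive length from $i$ to $j$.
Every subset of $J$ inherits this order.
A \emph{chain} is a totally ordered set of jobs.

The \emph{size} of job $j$ is $a_j=t_j(1)$.
For $Y\subseteq J$, put
\[
a(Y)=\sum_{j\in Y}a_j,\qquad h(Y)=\max\{a(P):P\subseteq Y\text{ is a chain}\},
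\]
with $h(\emptyset)=0$.
Note that $h(Y\cup Y')\le h(Y)+h(Y')$.

Both procedures first construct a relaxed schedule in which some jobs take no time.

\begin{definition}[Outline]\label{def:outline}
An \emph{outline} $\sigma$ for $V\subseteq J$ gives each $j\in V$ times $0\le S_j\le C_j$ and an allocation $p_j\in[m]$.
Each job is either \emph{placed}, meaning $C_j-S_j\ge t_j(p_j)$, or \emph{collapsed}, meaning $C_j=S_j$ and $p_j=1$.
We require that $C_i\le S_j$ whenever $i\prec j$ in $V$, and that the \emph{load} $\sum_{j:S_j\le\tau<C_j}p_j$ is at most $m$ at every time $\tau$.
The \emph{batch} $Z_\tau$ consists of the collapsed jobs with $S_j=\tau$.
We set
\[
\len(\sigma)=\max_{j\in V}C_j,\qquad
\cost(\sigma)=\sum_{j\in V}p_jt_j(p_j)+m\sum_\tau h(Z_\tau).
\]
\end{definition}

We \emph{expand} an outline for $J$ into a schedule as follows.
Let $0=\tau_0<\dots<\tau_k$ list zero and all the values $S_j$ and $C_j$.
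For $i=0,\ldots,k$, perform two phases.
\begin{enumerate}
\item In the \emph{batch phase}, whenever a processor is idle and an unstarted job of $Z_{\tau_i}$ has all its predecessors completed, start such a job on that processor.
The phase ends as soon as all of $Z_{\tau_i}$ is complete.
\item If $i<k$, the \emph{regular phase} starts every placed job $j$ with $S_j=\tau_i$ on $p_j$ processors and lasts $\tau_{i+1}-\tau_i$ time units.
\end{enumerate}
A started job runs to completion regardless of phase boundaries.
In particular, placed jobs keep running during batch phases.
At the end, we delete all periods in which no job runs.

\subsection{Many Processors: Flows, Windows, and Slots}\label{sec:many}

This procedure has integer parameters $q\ge2$ and $M\ge1$ with
\begin{equation}\label{eq:budget}
M+1+q^2+\frac mq\le m.
\end{equation}
Suppose that job $j$ may use $y>0$ processors on average.
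It can achieve this by running on $p$ processors in a random one of $\lceil p/y\rceil$ consecutive slots of length $t_j(p)$.
For the best $p$, these slots fit into a window of length
\begin{equation}\label{eq:phi}
\varphi_j(y)=\min_{p\in[m]}\Bigl(1+\frac py\Bigr)t_j(p).
\end{equation}
The function $\varphi_j$ is positive and decreasing.

Build an acyclic network with a source $s$, a sink $s'$, and nodes $j^-,j^+$ for every job.
It has uncapacitated arcs of profit zero from $s$ to every $j^-$, from every $j^+$ to $s'$, and from $i^+$ to $j^-$ for $(i,j)\in E$.
It also has $nM+1$ parallel arcs of capacity one from $j^-$ to $j^+$, of which the $\ell$th has profit $\varphi_j(\ell/n)$.
An $s$--$s'$ flow of value $nM$ exists, since a single job can carry it.
Compute an integral flow of this value with maximum profit, together with optimal node potentials $\pi$, normalised by $\pi(s)=0$.
The optimality conditions for minimum-cost flows~\cite[Chapter~9]{AMO93} state that every arc $(u,v)$ of profit $g$ satisfies
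\begin{equation}\label{eq:slackness}
\begin{aligned}
\pi(v)-\pi(u)&\ge g&&\text{if the arc is not saturated},\\
\pi(v)-\pi(u)&\le g&&\text{if the arc carries positive flow}.
\end{aligned}
\end{equation}
Let $x_j$ be the total flow from $j^-$ to $j^+$.
Define the \emph{rate} and the \emph{window} of $j$, and the horizon, by
\[
y_j=\frac{x_j+1}{n},\qquad I_j=[\pi(j^-),\pi(j^+)),\qquad T=\pi(s').
\]

Call $j$ \emph{wide} if $y_j\ge q$ and \emph{thin} otherwise.
Let $\widehat p_j$ attain the minimum in $\varphi_j(y_j)$, and set
\begin{equation}\label{eq:allocation}
p_j=\begin{cases}
\lfloor y_j\rfloor,&\text{if $j$ is wide},\\
\min\{\widehat p_j,q^2\},&\text{if $j$ is thin},
\end{cases}
\qquad k_j=\Bigl\lceil\frac{p_j}{y_j}\Bigr\rceil.
\end{equation}
Since $1/n\le y_j\le M+1\le m$, we have $p_j\in[m]$ and $k_j\le mn$.
Every wide job has $k_j=1$.
Put $\gamma=1+1/q$.
The \emph{slots} of $j$ are $k_j$ consecutive half-open intervals of length $t_j(p_j)$, the first of which starts at $\gamma\pi(j^-)$.

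Suppose that one slot has been selected for each job.
Job $j$ is \emph{congested} if the jobs whose selected slots contain the start of $j$'s slot, including $j$, have total allocation at least $m$.
We collapse every congested job at the start of its slot and place every other job in its slot.

It remains to select the slots.
Regard them initially as independent and uniformly random.
Then fix them one job at a time, always taking a slot that minimises the conditional expectation of the total size of the congested jobs.

\subsection{Few Processors: Cuts and Batches}\label{sec:few}

This procedure has a rational parameter $\delta\in(0,1]$.
Define
\[
\Delta=\frac{\delta\,a(J)}n,\qquad
\Gamma=\Delta\mathbb Z\cap[0,2a(J)],\qquad
K=\Bigl\lfloor\frac2{\delta^2}\Bigr\rfloor+2m.
\]
A \emph{placement} of $j$ is a triple $(S_j,C_j,p_j)\in\Gamma\times\Gamma\times[m]$ with $C_j-S_j\ge t_j(p_j)$.

A subset of $V$ is an \emph{upper set} of $V$ if it contains all successors in $V$ of its members.
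\emph{Lower sets} are defined in the same way with predecessors.
Let $\Up(A)$ consist of $A$ and all its successors in $J$, and let $\Down(A)$ consist of $A$ and all its predecessors in $J$.
A job set is \emph{simple} if it equals $U\cap D$, where $U$ is either $J$ or $\Up(A)$ with $|A|\le K$, and $D$ is either $J$ or $\Down(B)$ with $|B|\le K$.

\begin{definition}[State]
A \emph{state} $(\alpha,\beta,V,F)$ consists of grid points $\alpha\le\beta$ in $\Gamma$, a simple set $V$, and a set $F\subseteq V$ of at most $2m$ jobs, together with placements that form an outline for $F$.
The jobs of $X=V\setminus F$ are \emph{free}.
A \emph{solution} of the state is an outline for $V$ that keeps the placements of $F$ and has $\alpha\le S_j\le C_j\le\beta$ for all $j\in X$.
Its \emph{free cost} is $\sum_{j\in X}p_jt_j(p_j)+m\sum_\tau h(Z_\tau)$.
\end{definition}

The set $F$ will record the jobs that run at an end of the interval.
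A \emph{split} of a state consists of a time $\tau\in\Gamma$, a partition of $X$ into possibly empty sets $X_L,X_R,Z$ and a nonempty set $Q$, and placements of the jobs in $Q$ with $\alpha\le S_j\le\tau<C_j\le\beta$.
It defines
\begin{equation}\label{eq:children}
\begin{aligned}
F_L&=\{j\in F\cup Q:S_j<\tau\},&\qquad V_L&=X_L\cup F_L,\\
F_R&=\{j\in F\cup Q:C_j>\tau\},&V_R&=X_R\cup F_R.
\end{aligned}
\end{equation}
The split is \emph{valid} if $V_L$ is a lower set of $V$, if $V_R$ is an upper set of $V$, and if its \emph{children} $\mathcal L=(\alpha,\tau,V_L,F_L)$ and $\mathcal R=(\tau,\beta,V_R,F_R)$ are states.

A state without free jobs has value zero.
For every other state, let
\begin{equation}\label{eq:recurrence}
\val(\alpha,\beta,V,F)=\min\Bigl\{\sum_{j\in Q}p_jt_j(p_j)+a(Z)+m\,h(Z)+\val(\mathcal L)+\val(\mathcal R)\Bigr\}.
\end{equation}
The minimum ranges over all valid splits and is infinite if there are none.
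Since $Q\ne\emptyset$, both children have fewer free jobs, so the recurrence is well founded.
We choose $\beta\in\Gamma$ to minimise
\begin{equation}\label{eq:root}
(m-1)\beta+\val(0,\beta,J,\emptyset).
\end{equation}
We then follow the minimising splits from this state, each time placing $Q$ as specified and collapsing $Z$ at time $\tau$.

Algorithm~\ref{alg:main} chooses between the two procedures by a threshold $m_0$.

\begin{algorithm}[H]
\caption{Constructing and Expanding an Outline}\label{alg:main}
\begin{algorithmic}[1]
\Require A monotone instance; parameters $m_0,q,M,\delta$, with~\eqref{eq:budget} satisfied if $m\ge m_0$
\If{$m\ge m_0$}
\State Compute the flow, the potentials, and the allocations~\eqref{eq:allocation}.
\State Select the slots by conditional expectations.
\State Obtain $\sigma$ by collapsing the congested jobs and placing the others.
\Else
\State Evaluate~\eqref{eq:recurrence} for all states.
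\State Obtain $\sigma$ from the state that minimises~\eqref{eq:root}.
\EndIf
\State \Return the expansion of $\sigma$.
\end{algorithmic}
\end{algorithm}

\section{Parameterised Analysis}\label{sec:analysis}

We first bound the makespan of an expansion, and then study the outlines built by the two procedures.
Fix an optimal schedule, and let $p_j^*$, $d_j^*=t_j(p_j^*)$, and $w_j^*=p_j^*d_j^*$ be its allocations, durations, and work values.
Monotonicity gives $a_j\le w_j^*$.
The jobs of a chain run one after another, and running all jobs sequentially on one processor is feasible.
Hence
\begin{equation}\label{eq:opt}
\sum_{j\in P}d_j^*\le\OPT\quad\text{for every chain }P,\qquad
\OPT\le a(J)\le\sum_{j\in J}w_j^*\le m\OPT.
\end{equation}

\begin{lemma}\label{lem:expand}
The expansion of an outline $\sigma$ for $J$ is a feasible schedule with
\begin{equation}\label{eq:expand-area}
m\,\Cmax\le(m-1)\len(\sigma)+\cost(\sigma).
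\end{equation}
If the load of $\sigma$ never exceeds $m-1$, then also
\begin{equation}\label{eq:expand-serial}
\Cmax\le\len(\sigma)+\sum_\tau a(Z_\tau).
\end{equation}
\end{lemma}

\begin{proof}
Consider the beginning of batch phase $i$.
All earlier batches are complete.
So is every placed job $j$ with $C_j\le\tau_i$, because the regular phases since its start have lasted $\tau_i-S_j\ge t_j(p_j)$.
Thus every predecessor of a job with $S_j=\tau_i$ is either complete or in $Z_{\tau_i}$.
It follows that the batch phase terminates, and that the jobs started in regular phase $i$ have all their predecessors completed.
Every job running in that regular phase has $S_j\le\tau_i<C_j$, so together they use at most $m$ processors.
Batch phases start jobs only on idle processors.
The schedule is therefore feasible, and deleting empty periods keeps it so.

We apply Graham's argument~\cite{Gra66} to each nonempty batch.
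Start from its last-finishing job, and repeatedly pass to the last-finishing predecessor within the batch for as long as there is one.
This gives a chain.
At any moment of the phase at which no job of the chain runs, its next job has all predecessors completed, so no processor is idle.
The phase thus contains at most $h(Z_{\tau_i})$ time with an idle processor.
The regular phases last $\len(\sigma)$ in total.
Once empty periods are deleted, at most $m-1$ processors are idle at any time, so
\[
m\,\Cmax\le\sum_jp_jt_j(p_j)+(m-1)\Bigl(\len(\sigma)+\sum_\tau h(Z_\tau)\Bigr).
\]
This implies~\eqref{eq:expand-area}.

A placed job that runs in batch phase $i$ has $S_j<\tau_i<C_j$.
If the load is at most $m-1$, these jobs leave a processor available, so some job of the batch runs at every moment of the phase.
The phase then lasts at most $a(Z_{\tau_i})$, which proves~\eqref{eq:expand-serial}.
\end{proof}

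\subsection{Windows and Congestion}

The next lemma is the source of the factor two for many processors.
The flow balances path lengths against work without rounding any allocation, which is why convexity is not needed.

\begin{lemma}\label{lem:windows}
The rates and windows have the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every window has length $|I_j|\ge\varphi_j(y_j)$.
\item All windows lie in $[0,T)$, and $I_i$ ends no later than $I_j$ begins whenever $i\prec j$.
\item For every time $\tau$, we have $\sum_{j:\tau\in I_j}y_j\le M+1$.
\item The horizon satisfies $T\le(1+m/M)\OPT$.
\end{enumerate}
\end{lemma}

\begin{proof}
The network is acyclic, so the flow decomposes into $nM$ unit paths.
Each path visits a chain of jobs, and job $j$ lies on exactly $x_j\le nM$ of the paths.

At least one of the first $x_j+1$ parallel arcs of $j$ is unused.
Its profit is at least $\varphi_j(y_j)$, so~\eqref{eq:slackness} gives $\pi(j^+)-\pi(j^-)\ge\varphi_j(y_j)>0$.
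This is~(i).
Uncapacitated arcs are never saturated.
Hence $\pi(j^-)\ge0$ and $\pi(j^+)\le T$ for all $j$, and $\pi(i^+)\le\pi(j^-)$ for $(i,j)\in E$.
Together with~(i), this gives~(ii).

By~(ii), jobs whose windows contain $\tau$ are pairwise incomparable, so each path visits at most one of them.
Their rates therefore sum to at most $(nM+n)/n$, proving~(iii).

If $x_j\ge1$, some used parallel arc of $j$ has index at least $x_j$.
By~\eqref{eq:slackness}, and by taking $p=p_j^*$ in~\eqref{eq:phi},
\[
|I_j|\le\varphi_j(x_j/n)\le d_j^*+\frac{n\,w_j^*}{x_j}.
\]
Both ends of a used uncapacitated arc have the same potential.
Thus the window lengths along each of the paths sum to exactly $T$.
Summing over the paths and using~\eqref{eq:opt}, we obtain
\[
nMT=\sum_jx_j|I_j|\le\sum_jx_jd_j^*+n\sum_jw_j^*\le nM\OPT+nm\OPT.
\]
Division by $nM$ proves~(iv).
\end{proof}

We next check that stretching time by $\gamma$ pays for the floor and the cap in~\eqref{eq:allocation}.

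\begin{lemma}\label{lem:slots}
All slots of job $j$ lie in $\gamma I_j=[\gamma\pi(j^-),\gamma\pi(j^+))$.
Every selection of slots yields an outline for $J$ of length at most $\gamma T$ whose load never exceeds $m-1$.
\end{lemma}

\begin{proof}
Drop the index $j$.
By Lemma~\ref{lem:windows}(i), the first statement follows if $k\,t(p)\le\gamma\varphi(y)$.
The choice of $\widehat p$ gives $t(\widehat p)\le\varphi(y)$ and $\widehat p\,t(\widehat p)\le y\varphi(y)$.

Suppose that the job is wide, so that $k=1$ and $p=\lfloor y\rfloor\ge q$.
If $p\ge\widehat p$, then $t(p)\le t(\widehat p)\le\varphi(y)$.
Otherwise, monotonicity of work gives
\[
t(p)\le\frac{\widehat p\,t(\widehat p)}p\le\frac yp\,\varphi(y)\le\gamma\varphi(y).
\]
Now suppose that the job is thin.
We have $k\,t(p)\le(1+p/y)t(p)$, which equals $\varphi(y)$ if $p=\widehat p$.
Otherwise $p=q^2<\widehat p$, and $y<q$ gives
\[
\Bigl(1+\frac py\Bigr)t(p)=\Bigl(1+\frac y{q^2}\Bigr)\frac{p\,t(p)}y
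\le\gamma\,\frac{\widehat p\,t(\widehat p)}y\le\gamma\varphi(y).
\]

The precedence condition and the length bound now follow from Lemma~\ref{lem:windows}(ii).
For the load, consider the placed jobs whose slots contain a given time, and take one whose slot starts last.
All their slots contain that start.
Since this job is not congested, their total allocation is at most $m-1$.
\end{proof}

Only thin jobs make a random choice, and their allocations are at most $q^2$.
This makes congestion unlikely.
We use Bernstein's inequality in the following form~\cite[Chapter~2]{BLM13}.
If $\xi$ is a sum of independent random variables, each within $b$ of its mean, and $\operatorname{Var}\xi\le v$, then
\begin{equation}\label{eq:bernstein}
\Pr[\xi-\mathbb E\xi\ge\lambda]\le\exp\Bigl(-\frac{\lambda^2}{2(v+b\lambda/3)}\Bigr)\qquad(\lambda>0).
\end{equation}

\begin{lemma}\label{lem:many}
Under condition~\eqref{eq:budget}, the outline of Section~\ref{sec:many} expands to a schedule with
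\begin{equation}\label{eq:many}
\frac{\Cmax}{\OPT}\le\Bigl(1+\frac1q\Bigr)\Bigl(1+\frac mM\Bigr)+m\exp\Bigl(-\frac m{2q^4}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Select the slots independently and uniformly.
Fix a job $j$ and condition on its slot, which starts at some time $\tau\in\gamma I_j$.
For $i\ne j$, let $\xi_i=p_i$ if the selected slot of $i$ contains $\tau$, and let $\xi_i=0$ otherwise.
Put $\xi=\sum_{i\ne j}\xi_i$.

At most one slot of $i$ contains $\tau$, so $\mathbb E\xi_i\le p_i/k_i\le y_i$.
Moreover, $\xi_i=0$ unless $\tau/\gamma\in I_i$.
Lemma~\ref{lem:windows}(iii) therefore gives $\mathbb E\xi\le M+1-y_j$.
Both cases of~\eqref{eq:allocation} satisfy $p_j\le y_j+q^2$.
If $j$ is congested, then $\xi\ge m-p_j$, and~\eqref{eq:budget} yields
\[
\xi-\mathbb E\xi\ge m-q^2-(M+1)\ge\frac mq.
\]
The variable $\xi_i$ is constant for a wide job and lies in $[0,q^2]$ for a thin job.
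Hence $\operatorname{Var}\xi\le q^2\,\mathbb E\xi\le q^2(M+1)$.
Apply~\eqref{eq:bernstein} with $b=q^2$, $v=q^2(M+1)$, and $\lambda=m/q$.
Condition~\eqref{eq:budget} gives $v+b\lambda/3\le q^2m$, so $j$ is congested with probability at most $\exp(-m/(2q^4))$.

Since $a(J)\le m\OPT$, the expected total size of the congested jobs is at most $m\exp(-m/(2q^4))\OPT$.
Fixing a minimising slot never increases the conditional expectation, so the slots selected by the algorithm satisfy the same bound.
Now combine~\eqref{eq:expand-serial} with Lemmas~\ref{lem:slots} and~\ref{lem:windows}(iv).
\end{proof}

\subsection{Decomposing an Optimal Schedule}

We turn to the dynamic program.
We first show that every finite value is backed by an outline.

\begin{lemma}\label{lem:sound}
If a state has finite value, then following the minimising splits yields a solution whose free cost is at most that value.
\end{lemma}

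\begin{proof}
We use induction on the number of free jobs.
If there are none, the placements of $F$ form the solution.
Otherwise, take a minimising split and the solutions of its children.
They agree on $V_L\cap V_R=F_L\cap F_R$.
They cover $V\setminus Z$, because each $j\in F\cup Q$ has $S_j<C_j$ and so lies in $F_L\cup F_R$.
Combine them and collapse $Z$ at time $\tau$.
All free jobs then lie within $[\alpha,\beta]$, and
\begin{equation}\label{eq:sides}
C_j\le\tau\quad\text{for }j\in V\setminus V_R,\qquad
S_j\ge\tau\quad\text{for }j\in V\setminus V_L.
\end{equation}
Thus only jobs of $V_L$ contribute to the load before $\tau$, and only jobs of $V_R$ contribute from $\tau$ onwards.
The load is therefore at most $m$.

Let $i\prec j$ in $V$.
If $i\in V_R$, then both jobs lie in the upper set $V_R$.
If $j\in V_L$, then both lie in the lower set $V_L$.
In these cases the solution of a child gives $C_i\le S_j$.
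In the remaining case,~\eqref{eq:sides} gives $C_i\le\tau\le S_j$.

Finally, the jobs of $Z$ have total work $a(Z)$.
Batches at the same time may merge, but $h$ is subadditive.
The free cost is thus at most the right-hand side of~\eqref{eq:recurrence}.
\end{proof}

To bound the value from above, we decompose an optimal schedule.
We first move that schedule to the grid, as proved in Appendix~\ref{app:grid}.

\begin{lemma}\label{lem:grid}
There is an outline $\sigma^*$ for $J$ with all times in $\Gamma$ that places every job $j$ with allocation $p_j^*$ and has $\len(\sigma^*)\le\OPT+\delta\,a(J)$.
\end{lemma}

The jobs after a cut of $\sigma^*$ need not form a simple set, because many of them can be minimal.
Many minimal jobs, however, offer much parallelism.
The next lemma uses this to remove a batch with short chains so that only a few minimal jobs remain.

\begin{lemma}\label{lem:peel}
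Let $Y\subseteq J$ and $\lambda>0$ satisfy $a_j\le\lambda$ for all $j\in Y$.
Then $Y$ has a lower set $Z$ such that
\[
h(Z)\le\delta\,\bigl(a(Z)+\lambda\bigr)
\]
and $Y\setminus Z$ has at most $2/\delta^2$ minimal jobs.
The same holds with an upper set and maximal jobs.
\end{lemma}

\begin{proof}
For $j\in Y$, let $c_j$ be the largest total size of a chain in $Y$ that ends at $j$.
Then $c_j-a_j$ is the largest $c_i$ over the predecessors $i$ of $j$ in $Y$, or zero if there are none.
For $\theta\ge0$, put $Y(\theta)=\{j\in Y:c_j\le\theta\}$.
This is a lower set of $Y$ with $h(Y(\theta))\le\theta$.
A job $j$ is a minimal job of $Y\setminus Y(\theta)$ exactly when
\begin{equation}\label{eq:minimal}
c_j-a_j\le\theta<c_j.
\end{equation}

The set of all $\theta\ge0$ with $\theta\le\delta\,a(Y(\theta))$ contains zero and is bounded.
It also contains its supremum $\theta_0$, because $a(Y(\theta))$ is nondecreasing.
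It does not contain $\theta_0+2\lambda$.
The set $Y'=Y(\theta_0+2\lambda)\setminus Y(\theta_0)$ therefore satisfies
\[
\delta\,a(Y')<(\theta_0+2\lambda)-\theta_0=2\lambda.
\]

Let $N(\theta)$ be the number of jobs satisfying~\eqref{eq:minimal}.
A job counted at some $\theta\in[\theta_0,\theta_0+\delta\lambda]$ has $\theta_0<c_j\le\theta+a_j\le\theta_0+2\lambda$, and so belongs to $Y'$.
Each job $j$ is counted on an interval of length $a_j$.
Hence
\[
\int_{\theta_0}^{\theta_0+\delta\lambda}N(\theta)\,d\theta\le a(Y')<\frac{2\lambda}\delta,
\]
and some $\theta$ in this range has $N(\theta)\le2/\delta^2$.
For $Z=Y(\theta)$, we get
\[
h(Z)\le\theta_0+\delta\lambda\le\delta\,a(Y(\theta_0))+\delta\lambda\le\delta\,\bigl(a(Z)+\lambda\bigr).
\]
Reversing the order proves the second statement.
\end{proof}

We will always cut at the start of the largest free job.
That job is no longer free after the cut, so it can pay for the additive term $\delta\lambda$ and is never charged again.
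Consequently, the error does not grow with the depth of the recursion.

\begin{lemma}\label{lem:complete}
We have $\val(0,\len(\sigma^*),J,\emptyset)\le\sum_{j\in J}w_j^*+2m\delta\,a(J)$.
\end{lemma}

\begin{proof}
In this proof, all times and placements are those of $\sigma^*$.
Call a state $(\alpha,\beta,V,F)$ \emph{faithful} if the jobs of $F$ carry these placements and
\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item every $j\in F$ satisfies $S_j\le\alpha<C_j$ or $S_j<\beta\le C_j$;
\item every free job satisfies $\alpha\le S_j<C_j\le\beta$.
\end{enumerate}
The state in the lemma is faithful.
It therefore suffices to prove that every faithful state with free set $X$ satisfies
\begin{equation}\label{eq:induction}
\val(\alpha,\beta,V,F)\le\sum_{j\in X}(w_j^*+2m\delta a_j).
\end{equation}
We use induction on $|X|$, the case $X=\emptyset$ being immediate.

Let $u$ be a free job of largest size, and put $\tau=S_u$.
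Then $\alpha\le\tau<\beta$.
Partition $X$ into
\[
X^-=\{j\in X:C_j\le\tau\},\quad
Q=\{j\in X:S_j\le\tau<C_j\},\quad
X^+=\{j\in X:S_j>\tau\}.
\]
We have $u\in Q$.
Define $F_L$ and $F_R$ by~\eqref{eq:children}, and let
\begin{align*}
Y^-&=\{j\in X^-:j\text{ has no successor in }F_L\},\\
Y^+&=\{j\in X^+:j\text{ has no predecessor in }F_R\}.
\end{align*}
Lemma~\ref{lem:peel} with $\lambda=a_u$ gives an upper set $Z^-$ of $Y^-$ and a lower set $Z^+$ of $Y^+$.
Complete the split by setting
\[
Z=Z^-\cup Z^+,\qquad X_L=X^-\setminus Z^-,\qquad X_R=X^+\setminus Z^+.
\]
The following three claims show that it is valid and has faithful children.

\begin{claim}\label{cl:boundary}
Both children satisfy \textup{(F1)} and \textup{(F2)}, and $|F_L|,|F_R|\le2m$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:boundary}]
\renewcommand{\qedsymbol}{\ensuremath{\blacksquare}}
Condition (F2) follows from the definitions of $X^-$ and $X^+$.
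Let $j\in F_L$.
If $C_j\ge\tau$, then $S_j<\tau\le C_j$.
Otherwise $C_j<\tau<\beta$, so $j\in F$, and (F1) for the parent gives $S_j\le\alpha<C_j$.
Now let $j\in F_R$.
If $S_j\le\tau$, then $S_j\le\tau<C_j$.
Otherwise $S_j>\tau\ge\alpha$, so $j\in F$, and (F1) for the parent gives $S_j<\beta\le C_j$.
This proves (F1) for both children.
Jobs satisfying the same alternative of (F1) all contribute to the load of $\sigma^*$ at a common time, so there are at most $m$ of each kind.
\end{proof}

\begin{claim}\label{cl:closed}
The set $V_R$ is an upper set of $V$, and $V_L$ is a lower set of $V$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:closed}]
\renewcommand{\qedsymbol}{\ensuremath{\blacksquare}}
By construction,
\[
V_R=\{j\in V:C_j>\tau\}\setminus Z^+,\qquad
V_L=\{j\in V:S_j<\tau\}\setminus Z^-.
\]
Let $i\prec j$ in $V$, and suppose that $i\in V_R$ but $j\notin V_R$.
Since $C_j>C_i>\tau$, we have $j\in Z^+\subseteq Y^+$.
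Hence neither $i$ nor any predecessor of $i$ lies in $F_R$, and so $i\in Y^+$.
As $Z^+$ is a lower set of $Y^+$, this forces $i\in Z^+$, contradicting $i\in V_R$.

Similarly, suppose that $j\in V_L$ but $i\notin V_L$.
Since $S_i<S_j<\tau$, we have $i\in Z^-\subseteq Y^-$.
Neither $j$ nor any successor of $j$ then lies in $F_L$, so $j\in Y^-$.
This forces $j\in Z^-$, again a contradiction.
\end{proof}

\begin{claim}\label{cl:simple}
The sets $V_L$ and $V_R$ are simple.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:simple}]
\renewcommand{\qedsymbol}{\ensuremath{\blacksquare}}
Write $V=U\cap D$ as in the definition of a simple set, and let $A$ be the set of minimal jobs of $V_R$.
A job of $A\setminus F_R$ has no predecessor in $F_R$, so it lies in $Y^+\setminus Z^+$.
It is minimal there, because $Y^+\setminus Z^+\subseteq V_R$.
Thus $|A|\le2m+\lfloor2/\delta^2\rfloor=K$.
Claim~\ref{cl:closed} gives $V_R=\Up(A)\cap U\cap D$.
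Since $U$ is an upper set of $J$ containing $A$, we have $\Up(A)\subseteq U$.
Therefore $V_R=\Up(A)\cap D$.

Likewise, each maximal job of $V_L$ lies in $F_L$ or is maximal in $Y^-\setminus Z^-$.
The set $B$ of these jobs has $|B|\le K$ and $\Down(B)\subseteq D$, so $V_L=U\cap\Down(B)$.
\end{proof}

The placements of $F_L$ and $F_R$ form outlines, since they are restrictions of $\sigma^*$.
The children are thus faithful states and the split is valid.
By Lemma~\ref{lem:peel} and $u\in Q$,
\[
h(Z)\le h(Z^-)+h(Z^+)\le\delta\,\bigl(a(Z)+2a_u\bigr)\le2\delta\,a(Q\cup Z).
\]
Together with $a_j\le w_j^*$, this gives
\[
\sum_{j\in Q}w_j^*+a(Z)+m\,h(Z)\le\sum_{j\in Q\cup Z}(w_j^*+2m\delta a_j).
\]
Adding the inductive bounds for $X_L$ and $X_R$ in~\eqref{eq:recurrence} proves~\eqref{eq:induction}.
\end{proof}

\begin{lemma}\label{lem:few}
The outline of Section~\ref{sec:few} expands to a schedule with
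\[
\Cmax\le\Bigl(2-\frac1m+3m\delta\Bigr)\OPT.
\]
\end{lemma}

\begin{proof}
In a state $(0,\beta,J,\emptyset)$ every job is free, so a solution has length at most $\beta$ and its free cost is its cost.
By Lemma~\ref{lem:sound} and~\eqref{eq:expand-area}, $m\,\Cmax$ is at most the minimum of~\eqref{eq:root}.
Evaluating~\eqref{eq:root} at $\beta=\len(\sigma^*)$ and applying Lemmas~\ref{lem:grid} and~\ref{lem:complete}, we obtain
\begin{align*}
m\,\Cmax&\le(m-1)\bigl(\OPT+\delta\,a(J)\bigr)+\sum_jw_j^*+2m\delta\,a(J)\\
&\le(2m-1)\OPT+3m^2\delta\OPT.
\end{align*}
The last inequality uses~\eqref{eq:opt}.
\end{proof}

\section{Choosing the Parameters}\label{sec:parameters}

A larger $q$ reduces the stretch of the windows but increases the variance of the load.
The following choice keeps both effects small.

\begin{lemma}\label{lem:parameters}
Let $q\ge6$ and $m\ge2$ be integers with $m\ge4q^4\ln m$, and let $M=\lceil(1-2/q)m\rceil$.
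Then~\eqref{eq:budget} holds, and the right-hand side of~\eqref{eq:many} is at most $2+6/q$.
The hypothesis on $m$ is satisfied whenever $m\ge8q^5$.
\end{lemma}

\begin{proof}
Since $\ln m>1/2$, we have $m\ge2q^4$ and hence $m/q\ge q^2+2$.
Therefore
\[
M+1+q^2+\frac mq\le m-\frac mq+q^2+2\le m.
\]
Next, $m/M\le q/(q-2)$ and $q\ge6$ give
\[
\Bigl(1+\frac1q\Bigr)\Bigl(1+\frac mM\Bigr)
\le\frac{2(q^2-1)}{q(q-2)}
=2+\frac1q\Bigl(4+\frac6{q-2}\Bigr)\le2+\frac{11}{2q}.
\]
The remaining term of~\eqref{eq:many} is at most $m\exp(-2\ln m)=1/m\le1/(2q)$.

For the last statement, note that $8\cdot6^5<e^{12}$ and that $2q-5\ln q$ is increasing for $q\ge6$.
Thus $\ln(8q^5)\le2q$.
Since $x/\ln x$ is increasing for $x\ge3$, every $m\ge8q^5$ has $m/\ln m\ge8q^5/(2q)=4q^4$.
\end{proof}

For a rational $\eps\in(0,1]$, we run Algorithm~\ref{alg:main} with
\begin{equation}\label{eq:choice}
q=\Bigl\lceil\frac6\eps\Bigr\rceil,\qquad
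m_0=8q^5,\qquad
M=\Bigl\lceil\Bigl(1-\frac2q\Bigr)m\Bigr\rceil,\qquad
\delta=\frac\eps{3m}.
\end{equation}

\section{The Approximation Guarantee and Running Time}\label{sec:final}

Because the tables are explicit, the input length is at least $nm$.
An expansion has $O(n)$ phases and events, so it takes polynomial time.

\begin{proof}[Proof of Theorem~\ref{thm:ranges}]
For~(a), let $q$ be the largest integer with $4q^4\lceil\log_2m\rceil\le m$.
For all $m$ above an absolute constant, we have $q\ge6$ and $q=\Theta((m/\log m)^{1/4})$.
Lemmas~\ref{lem:many} and~\ref{lem:parameters} then give the ratio $2+6/q$.
The finitely many smaller values of $m$ do not affect the statement and can be handled by a sequential schedule.

We show that the procedure of Section~\ref{sec:many} takes polynomial time, uniformly over all $q$ and $M$ satisfying~\eqref{eq:budget}.
The network has $O(n^2m)$ arcs with rational profits of polynomial bit length.
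The flow and the potentials can therefore be computed in polynomial time.
Each job has at most $mn$ slots, so at most $mn^2$ conditional expectations are needed.
By linearity, each of them reduces to computing, for every job $j$ and every slot still open to it, the probability that $\xi\ge m-p_j$, with $\xi$ as in the proof of Lemma~\ref{lem:many}.
Given the slots fixed so far, $\xi$ is a sum of $n-1$ independent variables with values in $\{0,\ldots,m\}$.
Repeated convolution computes its distribution exactly.
All probabilities have the common denominator $\prod_ik_i\le(mn)^n$, so their bit lengths are polynomial.

For~(b), take $\delta=\eps/(3m)$.
Lemma~\ref{lem:few} gives the ratio $2-1/m+\eps$.
We have $K=O(m^2/\eps^2)$ and $|\Gamma|\le2n/\delta+1=O(nm/\eps)$.
The number of states is at most
\[
|\Gamma|^2\,\bigl((n+1)^K+1\bigr)^2\,\bigl(nm|\Gamma|^2+1\bigr)^{2m}=(n+1)^{O(m^2/\eps^2)},
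\]
and they can be listed from their descriptions.
A valid split of a given state is determined by its two children.
Indeed, they specify $\tau$, $X_L$, $X_R$, and $Q=X\cap F_R$ with its placements, and $Z$ is the rest of $X$.
We can thus evaluate~\eqref{eq:recurrence} by trying all pairs of states.
Testing a split and computing the longest-chain value $h(Z)$ take polynomial time.
Each finite value is a sum of $O(n)$ table entries with integer coefficients at most $m$, so it has polynomial bit length.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eps$ is rational and at most one.
Use the parameters~\eqref{eq:choice}.
If $m\ge m_0$, Lemmas~\ref{lem:many} and~\ref{lem:parameters} give
\[
\Cmax\le(2+6/q)\OPT\le(2+\eps)\OPT,
\]
and the preceding proof shows that the running time is polynomial.
If $m<m_0$, Theorem~\ref{thm:ranges}(b) gives $\Cmax\le(2-1/m+\eps)\OPT$.
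In this case $m=O(\eps^{-5})$, so the running time is $(n+1)^{O(\eps^{-12})}$ times a polynomial in the input length.
Both branches are deterministic.
\end{proof}

\section{Declaration of Generative AI Use}
The results, proofs, and text of this paper were produced by an AI model.
No proof relies on a computer calculation.

\appendix
\section{Proof of Lemma~\ref{lem:grid}}\label{app:grid}

\begin{proof}[Proof of Lemma~\ref{lem:grid}]
Let $S_j^*$ and $C_j^*$ be the start and completion times in the optimal schedule.
Number the jobs $1,\ldots,n$ so that $S_1^*\le\dots\le S_n^*$, and define
\[
S_j=\Delta\bigl(\lfloor S_j^*/\Delta\rfloor+j-1\bigr),\qquad
C_j=\Delta\bigl(\lfloor C_j^*/\Delta\rfloor+j\bigr),\qquad
p_j=p_j^*.
\]
Then $C_j-S_j\ge C_j^*-S_j^*=t_j(p_j)$, so every job is placed.
By~\eqref{eq:opt},
\[
C_j\le\OPT+n\Delta=\OPT+\delta\,a(J)\le2a(J).
\]
This gives the length bound and shows that all times lie in $\Gamma$.

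If $C_i^*\le S_j^*$, then $S_i^*<S_j^*$, so $i\le j-1$ and hence $C_i\le S_j$.
In particular, all precedence constraints are preserved.
It also follows that jobs whose new intervals contain a common time have pairwise intersecting intervals in the optimal schedule.
Those intervals all contain the latest of their start times, so the allocations of these jobs sum to at most $m$.
\end{proof}

\end{document}
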